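# BCS and Eliashberg Theory for Interacting Fermi Gases at High Density

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the BCS and Eliashberg theories of superconductivity from many-body Hamiltonians in which pairs of all total momenta interact. We first take the thermodynamic limit, and then the limit $k_F\to\infty$ at a fixed dimensionless coupling. For a Fermi gas with a long-range repulsion and a short-range attraction in the Debye shell, we obtain the BCS free energy and order parameter at every temperature. For electrons coupled to phonons with arbitrary strength, we prove that the Green's function solves the Eliashberg equations, and we locate the superconducting transition. At small fixed coupling we also treat a band as wide as the Fermi energy, where the phonons are renormalized according to the random phase approximation.

## 1 Introduction

In 1953 Bohm and Pines [11] used the random phase approximation (RPA) to separate the electron gas into plasmons and quasi-electrons with a screened interaction. Bardeen and Pines [5] then added the lattice vibrations, following Fröhlich [21], and found that quasi-electrons near the Fermi surface can attract each other. From this attraction Bardeen, Cooper and Schrieffer [4] built their theory of superconductivity, keeping only the scattering of pairs with total momentum zero. Anderson [1] examined the discarded terms by a generalized RPA. Migdal [29] and Eliashberg [19] argued that all diagrams with crossing phonon lines are negligible when the phonon energies are small compared with the Fermi energy. Their equations are the basis of most calculations of critical temperatures.

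The first step of this story is now mathematically well understood. The RPA was justified in the mean-field regime by Benedikter, Nam, Porta, Schlein and Seiringer [7] and by Christiansen, Hainzl and Nam [16, 17]. An upper bound in the thermodynamic limit was proved in [6]. These works concern repulsive interactions, for which the state stays close to the Fermi sea.

The later steps have, to our knowledge, remained open. The BCS functional [23] and the Eliashberg equations [26] have been analyzed in depth, but as given models. BCS theory has been derived for the *reduced* Hamiltonian [10, 13] and for Kac-type versions of it [14, 28], where the long range of the pairing term is built into the model. For short-range interactions, constructive methods stop above the transition [18, 8]. Feldman, Magnen, Rivasseau and Trubowitz [20] proposed to go further by using the size of the Fermi surface as a large parameter.

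In the present paper we derive both theories without reducing the Hamiltonian, in the limit $k_F\to\infty$ considered in [16].

### 1.1 Model

We consider fermions with spin $\sigma\in\{\uparrow,\downarrow\}$ on the torus $[0,L]^3$, with momenta in $\frac{2\pi}{L}\mathbb Z^3$, at temperature $T=1/\beta$. Energies are measured in units of $k_F$, which is the excitation scale in [16]. For $K>0$ we set
$$
\xi_p=\frac{|p|^2-k_F^2}{k_F},\qquad S=\{p:|\xi_p|\le K\},\qquad M=\frac{L^3k_F^2}{4\pi^2}.
$$
Thus $S$ is the Debye shell and $M$ is the density of states per spin. Let $\rho_k=\sum_{p,\sigma}c^*_{p+k,\sigma}c_{p,\sigma}$, and let $\rho_k^S$ be the same sum restricted to $p,p+k\in S$. The free Hamiltonian with a pairing field $h\ge0$ is
$$
H_0(h)=\sum_{p,\sigma}\xi_pc^*_{p,\sigma}c_{p,\sigma}-h(P+P^*),\qquad P=\sum_{p\in S}c_{-p,\downarrow}c_{p,\uparrow}.
$$

The coupling is given by a continuous function $\lambda:[0,3]\to[0,\infty)$ with
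$$
\bar\lambda=\tfrac12\int_0^2\lambda(r)\,r\,dr>0 .
$$
We put $\lambda_k=\lambda(|k|/k_F)$ on $\mathcal K=\{k_c<|k|\le3k_F\}$, and $\lambda_k=0$ elsewhere. We assume that $0\le k_c=o(k_F)$ and that
$$
\lambda(0)=0\qquad\text{or}\qquad k_c\to\infty\ \text{ (arbitrarily slowly)}. \tag{1.1}
$$
This excludes an attraction between density waves of very long wavelength, which at strong coupling would favor phase separation. In [11, 5] these modes are split off into the plasmon. A constant $\lambda$ is allowed.

Our first Hamiltonian is purely fermionic:
$$
H_{\rm F}=H_0(h)+\frac1{2k_F^2L^3}\sum_{k\neq0}\hat V(k)\rho_k^*\rho_k-\frac1{2M}\sum_k\lambda_k(\rho^S_k)^*\rho^S_k . \tag{1.2}
$$
Here $\hat V\ge0$ is fixed and satisfies $\sup_{L\ge1}L^{-3}\sum_k\hat V(k)(1+|k|)<\infty$. The first two terms are the grand canonical gas of [16], with spin. The last term is an attraction at momentum transfers up to $2k_F$.

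Our second Hamiltonian is Fröhlich's:
$$
H_{\rm ep}=H_0(h)+\sum_{k\in\mathcal K}\Omega_ka_k^*a_k+\sum_{k\in\mathcal K}\sqrt{\frac{\lambda_k\Omega_k}{2M}}\,(a_k+a^*_{-k})\rho^S_k . \tag{1.3}
$$
The $a_k$ are bosonic, and $\Omega_k=\Omega(|k|/k_F)$ with $\Omega$ continuous on $[0,3]$ and positive on $(0,3]$. This covers both acoustic and optical phonons.

We write $\operatorname{Lim}A=a$ if $\lim_{k_F\to\infty}\limsup_{L\to\infty}|A-a|=0$. The free energy of $H$ is $F(H)=-T\log\operatorname{tr}e^{-\beta H}$, and $F(H)=\inf\sigma(H)$ if $\beta=\infty$.

### 1.2 Eliashberg Theory

Let $\omega_n=(2n+1)\pi T$ and $\nu_l=2l\pi T$. With the Nambu spinor $\Psi_p=(c_{p,\uparrow},c^*_{-p,\downarrow})$, the Green's function in the Gibbs state of $H=H_{\rm ep}$ is the $2\times2$ matrix
$$
\mathcal G_n(p)=\int_0^\beta e^{i\omega_ns}\langle e^{sH}\Psi_pe^{-sH}\Psi_p^*\rangle\,ds .
$$
Eliashberg theory predicts that $\mathcal G_n(p)\approx(\xi_p\sigma_3-\Phi_n\sigma_1-i\tilde\omega_n)^{-1}$, where the vectors $w_n=(\tilde\omega_n,\Phi_n)\in\mathbb R^2$ solve
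$$
w_n=(\omega_n,h)+T\sum_m\Lambda(\omega_n-\omega_m)\,g_m,\qquad
g_m=\int_{-K}^K\frac{w_m\,d\xi}{|w_m|^2+\xi^2}=2\arctan\Big(\frac K{|w_m|}\Big)\frac{w_m}{|w_m|}. \tag{1.4}
$$
The kernel is
$$
\Lambda(\nu)=\frac12\int_0^2\lambda(r)\frac{\Omega(r)^2}{\Omega(r)^2+\nu^2}\,r\,dr .
$$
It is even, decreasing in $|\nu|$ and $O(\nu^{-2})$. We also write $\Lambda$ for the matrix $\Lambda(\omega_n-\omega_m)$, and $g_n=(x_n,y_n)$.

For $K=\infty$ and $h=0$, equation (1.4) describes the critical points of a chain of unit vectors $e_n\in\mathbb R^2$ [32]. Let $e_n^{\rm nor}=(\operatorname{sgn}\omega_n,0)$ be the normal state. On configurations for which the first sum below is finite, define
$$
\mathcal E(e)=-\pi T\sum_n|\omega_n||e_n-e_n^{\rm nor}|^2+\mathcal I(e),\qquad
\mathcal I(e)=\pi^2T^2\sum_{n,m}\Lambda_{nm}\,(e_n\cdot e_m-e_n^{\rm nor}\cdot e_m^{\rm nor}).
$$
Let $z_n=|\omega_n+\pi T\sum_m\Lambda_{nm}\operatorname{sgn}\omega_m|$. The predicted critical temperature is determined by $\mathfrak k(\beta)=1$, where
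$$
\mathfrak k(\beta)=\pi T\,\|z^{-1/2}\Lambda z^{-1/2}\|_{\ell^2\to\ell^2}.
$$

### 1.3 Main Results

Our first result concerns the Fermi gas (1.2). Define
$$
I(\Phi)=2T\int_{-K}^K\log\frac{\cosh(\beta\sqrt{\xi^2+\Phi^2}/2)}{\cosh(\beta\xi/2)}\,d\xi ,
$$
with the obvious limit if $\beta=\infty$.

**Theorem 1.1 (BCS Theory).** *For all $K>0$, $0<\beta\le\infty$ and $h\ge0$,*
$$
\operatorname{Lim}\frac{F(H_0(0))-F(H_{\rm F})}{M}=\bar\lambda K^2+\max_{\Delta\ge0}\Big\{I(h+\Delta)-\frac{\Delta^2}{\bar\lambda}\Big\}. \tag{1.5}
$$
*In the Gibbs state, or in any ground state if $\beta=\infty$,*
$$
\lim_{h\downarrow0}\operatorname{Lim}\,M^{-1}\operatorname{Re}\langle P\rangle=\Delta_\beta/\bar\lambda .
$$
*Here $\Delta_\beta$ is the positive solution of the gap equation*
$$
1=\bar\lambda\int_0^K\frac{\tanh(\beta\sqrt{\xi^2+\Delta^2}/2)}{\sqrt{\xi^2+\Delta^2}}\,d\xi
$$
*if there is one, and $\Delta_\beta=0$ otherwise. In particular, $\Delta_\infty=K/\sinh(1/\bar\lambda)$.*

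**Remark 1.1.** The term $\bar\lambda K^2$ is the exchange energy. In the units of [16], the condensation energy is of order $k_F^3$ per volume, while the RPA correlation energy is of order $k_F$. No smallness of $\lambda$ or $V$ is assumed.

Next we turn to the phonon model, whose limit is not a Hartree–Fock–Bogolubov theory. Let $\mathcal P_K(h)=\operatorname{Lim}M^{-1}\big(F(H_{\rm ep}|_{\lambda=0})-F(H_{\rm ep})\big)$.

**Theorem 1.2 (Migdal–Eliashberg Theory).** *Let $K,\beta,h\in(0,\infty)$. Then (1.4) has exactly one solution with all $\Phi_n>0$, and for every $n$,*
$$
\operatorname{Lim}\frac1M\sum_{p\in S}\big\|\mathcal G_n(p)-(\xi_p\sigma_3-\Phi_n\sigma_1-i\tilde\omega_n)^{-1}\big\|=0 .
$$
*Moreover, if $g^t$ belongs to the solution with $\Lambda$ replaced by $t\Lambda$, then*
$$
\operatorname{Lim}\frac{\langle P\rangle}M=T\sum_ny_n,\qquad \mathcal P_K(h)=\int_0^1T^2\langle g^t,\Lambda g^t\rangle\,dt . \tag{1.6}
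$$

Since $\|P+P^*\|\le|S|$, the limit $\mathcal P_K(0)$ also exists. By concavity of $F$ in $h$, so does the order parameter $m_K=\lim_{h\downarrow0}\operatorname{Lim}\langle P\rangle/M$.

For large $K$, equation (1.4) with $h=0$ has a unique *normal solution*, meaning that $\Phi=0$ and $\tilde\omega_n/\omega_n\ge1$ for all $n$. Let $\mathcal P_K^{\rm nor}$ be the integral in (1.6) evaluated on the normal solutions.

**Theorem 1.3 (Superconducting Transition).** *For every $\beta<\infty$,*
$$
\lim_{K\to\infty}\big(\mathcal P_K(0)-\mathcal P_K^{\rm nor}\big)=\max_e\mathcal E(e).
$$

*(a) If $\mathfrak k(\beta)>1$, then $\max\mathcal E>0$ and $\liminf_{K\to\infty}m_K>0$.*

*(b) If $\mathfrak k(\beta)<1$, then $\max\mathcal E=0$ and $m_K=0$ for all large $K$.*

*Case (a) holds at all sufficiently low temperatures, and case (b) at all sufficiently high temperatures.*

Finally we remove the thin shell. We take $K=k_F$, so that all electrons with $|p|^2\le2k_F^2$ interact with the phonons. These electrons then screen the phonons through the Lindhard function
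$$
\chi(r)=\frac1\pi\int_{|u|,|u+k|\le\sqrt2}\frac{1_{|u|<1}-1_{|u+k|<1}}{|u+k|^2-|u|^2}\,du,\qquad |k|=r .
$$
In this case we weight the term $p$ of the pairing field by $h_p=\eta(1+|\xi_p|)$ instead of $h$, where $\eta=(\log k_F)^{-2}$.

**Theorem 1.4 (Full Band).** *There is a universal $\lambda_0>0$ with the following property. Let $K=k_F$, $k_c=0$, $\beta<\infty$ and $\lambda(r)\le\lambda_0r$. Define $\mathcal E$ and $\mathfrak k$ using the kernel*
$$
\Lambda_{\rm RPA}(\nu)=\frac12\int_0^2\frac{\lambda(r)\Omega(r)^2}{(1-\lambda(r)\chi(r))\Omega(r)^2+\nu^2}\,r\,dr .
$$
*Then the quantities*
$$
\frac1{2\pi M}\sum_{|\xi_p|\le\log^3k_F}\big(-i\operatorname{tr}\mathcal G_n(p),\,-\operatorname{tr}\sigma_1\mathcal G_n(p)\big),\qquad n\in\mathbb Z,
$$
*are bounded as $L\to\infty$ and then $k_F\to\infty$, and every limit point $(e_n)_n$ maximizes $\mathcal E$. Its anomalous component is nonzero if $\mathfrak k(\beta)>1$ and vanishes if $\mathfrak k(\beta)<1$.*

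**Remark 1.2.** Symmetry breaking is meant in the sense of Bogolubov's quasi-averages, with the field removed after, or together with, the limit $k_F\to\infty$. We do not prove long-range order at fixed $k_F$, and we do not include a short-range Coulomb repulsion. Theorem 1.4 concerns the Green's function only. Its pairing field is small relative to the energy $1+|\xi_p|$ of each electron, but not uniformly small.

### 1.4 Proof Strategy

**Hermitization.** Integrating out the electrons gives a measure on phonon paths with a positive determinant weight [9]. The Green's function becomes the average of a resolvent $(\mathcal H-ih)^{-1}$, where $\mathcal H$ is Girko's Hermitization [22] of the non-normal operator $\partial_s+\xi+X(s)$. Superconductivity then means that $\mathcal H$ has a positive density of states at zero. This is the Banks–Casher relation [3], which was adapted to pairing in [25].

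**Migdal's theorem.** A single phonon mode connects only a small fraction of the Fermi surface to itself. Gaussian matrices of this kind obey the non-crossing equation, which is the mechanism of intrinsic freeness found in [2]. Here that equation is (1.4).

**Removal of the determinant.** The determinant is of size $e^{O(M)}$, whereas the resolvent concentrates at a speed much larger than $M$. For the full band, we first extract the RPA contribution from the determinant and then use a transport inequality.

**Selection of the phase.** Positivity of $\Phi$ gives a Schur test, which certifies that the limit $h\downarrow0$ is a global maximizer of $\mathcal E$. Theorem 1.1 follows by comparing $H_{\rm F}$ with fast phonons through a Lang–Firsov transformation [27].

**Outline of the Paper.** Sections 2 and 3 contain the representation and two matrix lemmas. Theorems 1.2, 1.3, 1.1 and 1.4 are proved in Sections 4, 5, 6 and 7, respectively. The Appendix contains the lattice estimates.

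**Notation.** We write $\|\cdot\|_p$ for Schatten norms. The symbol $o(1)$ refers to the limit $\operatorname{Lim}$. Constants $C$ may depend on $\beta,\lambda,\Omega$ and, unless stated otherwise, on $K$ and $h$.

## 2 Reduction to a Random Resolvent

The electrons outside $S$ decouple in $H_{\rm ep}$, and we omit them. Let $\tau_k$ be the shift $p\mapsto p+k$ compressed to $\ell^2(S)$. Each pair $\pm k\in\mathcal K$ gives two real oscillators $j$, with coupling matrices
$$
X_j=\sqrt{\lambda_k/2M}\,(\tau_k+\tau_{-k})\qquad\text{and}\qquad X_j=i\sqrt{\lambda_k/2M}\,(\tau_k-\tau_{-k}).
$$
Let $\varpi_j=-i\partial/\partial q_j$ and $X=\sum_jq_jX_j$, and let $d\Gamma$ act on both spins. Then
$$
H_{\rm ep}=H_0(h)+\tfrac12\sum_j(\Omega_j^2\varpi_j^2+q_j^2-\Omega_j)+d\Gamma(X). \tag{2.1}
$$
The $X_j$ are Hermitian, have zero diagonal, are real in the basis of sines and cosines, and are mutually orthogonal in Hilbert–Schmidt norm. For fixed $K$, Lemma A.1 gives
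$$
\sum_jX_j^2\le C,\qquad \sum_j\|X_j\|_2^2\le CM,\qquad v^2:=\max_j\|X_j\|_2^2=o(1). \tag{2.2}
$$
Up to a constant, the electronic part of (2.1) is $\Psi^*B\Psi$, where
$$
B=B_0+\sigma_3X,\qquad B_0=\sigma_3\xi-\sigma_1h .
$$

Let $\gamma$ be the Gaussian law of the free periodic phonon paths $q_j(s)=\sum_l\hat q_j(l)e^{-i\nu_ls}$. It is determined by
$$
\mathbb E|\hat q_j(l)|^2=Td_j(\nu_l),\qquad d_j(\nu)=\frac{\Omega_j^2}{\Omega_j^2+\nu^2}.
$$
We denote by $\zeta=(\zeta_a)$ the normalized real and imaginary parts of the $\hat q_j(l)$. They are independent standard Gaussians. We write $X(s)=\sum_l\hat X_le^{-i\nu_ls}$ and
$$
|||X|||^2=\sum_l(1+|l|)^{1/2}\|\hat X_l\|_2^2 .
$$

On antiperiodic functions in $L^2([0,\beta];\mathbb C^2\otimes\ell^2(S))$ consider the self-adjoint operator
$$
\mathcal H=\mathcal H_0+\mathcal X,\qquad \mathcal H_0=i\sigma_1\partial_s+\sigma_2\xi,\qquad\mathcal X=\sigma_2X(s).
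$$
On the mode $(n,p)$, with time dependence $e^{-i\omega_ns}$, we have $\mathcal H_0=\omega_n\sigma_1+\xi_p\sigma_2$. Let $R=(\mathcal H-ih)^{-1}$ and $R_0=(\mathcal H_0-ih)^{-1}$, and let $R(n,p)$ denote the $2\times2$ diagonal blocks of $R$. In the next two propositions, $h$ may be any positive even function of $p$.

**Proposition 2.1.** *Let $u'(s)=-B(s)u(s)$ with $u(0)=1$, and let $\mathcal D=\det(1+u(\beta))$. Then*
$$
0<\mathcal D\le4^{|S|}\exp\int_0^\beta\|B(s)\|_1\,ds,\qquad \mathbb E_\gamma\mathcal D\ge1 .
$$
*With the probability measure $d\mu=\mathcal D\,d\gamma/\mathbb E_\gamma\mathcal D$ we have*
$$
\mathcal G_n(p)=\mathbb E_\mu[R(n,p)]\,i\sigma_1 .
$$

**Proof:** We have $i\sigma_1(\partial_s+B)=\mathcal H-ih$, and this operator is invertible. Hence $\partial_s+B$ has no antiperiodic null function, so $\mathcal D\neq0$. Since $B$ is real in the basis of sines and cosines, $\mathcal D$ is real. Scaling $q$ to zero shows that $\mathcal D>0$.

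Let $U(s,s')$ be the propagator of $-\Psi^*B\Psi$ on Fock space. Then $\operatorname{tr}U(\beta,0)=\mathcal D$, which gives the upper bound. Moreover,
$$
\operatorname{tr}\big[U(\beta,s)\Psi U(s,0)\Psi^*\big]=\mathcal D\,u(s)(1+u(\beta))^{-1}.
$$
The last matrix is the kernel of $(\partial_s+B)^{-1}=R\,i\sigma_1$ at $(s,0)$. The Feynman–Kac formula and the invariance of $\mu$ under time shifts now give the formula for $\mathcal G$.

Finally, $\mathbb E_\gamma\mathcal D$ is the electronic factor of the partition function. By the Peierls–Bogolubov inequality it is at least $\det(1+e^{-\beta B_0})\ge1$. $\square$

Let $\Pi_N$ be the projection onto the frequencies with $|n+\frac12|<N$. Let $R_N=(\Pi_N\mathcal H\Pi_N-ih)^{-1}$ on the range of $\Pi_N$.

**Proposition 2.2.** *With $C$ depending only on $\beta$,*
$$
\|\Pi_NR\Pi_N-R_N\|_1\le C(\min h)^{-2}N^{-1/4}|||X|||^2 .
$$

**Proof:** Write $\Pi=\Pi_N$. The resolvent identity gives $\Pi^\perp R\Pi=-\Pi^\perp R_0\mathcal XR\Pi$, and therefore
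$$
\Pi R\Pi-R_N=-R_N\Pi\mathcal X\Pi^\perp R\Pi=R_N(\Pi\mathcal X\Pi^\perp)(\Pi^\perp R_0\mathcal X)R\Pi .
$$
The two middle factors satisfy
$$
\|\Pi\mathcal X\Pi^\perp\|_2^2\le2\sum_l\min(|l|,2N)\|\hat X_l\|_2^2\le CN^{1/2}|||X|||^2,\qquad
\|\Pi^\perp R_0\mathcal X\|_2^2\le CN^{-1}|||X|||^2 . \qquad\square
$$

We will use three standard facts [12]. Let $\operatorname{Ent}(\mu|\gamma)$ denote the relative entropy.

- The entropy inequality: $\mathbb E_\mu f\le\operatorname{Ent}(\mu|\gamma)+\log\mathbb E_\gamma e^f$.
- The Gaussian Poincaré inequality: $\operatorname{Var}_\gamma f\le\mathbb E_\gamma|\nabla f|^2$.
- Gaussian concentration: $\log\mathbb E_\gamma e^{f-\mathbb E_\gamma f}\le\frac12\operatorname{Lip}(f)^2$.

**Proposition 2.3.** *For fixed $K$ we have $\mathbb E_\mu|||X|||^2\le CM$. Moreover, every Lipschitz function $f$ of $\zeta$ satisfies*
$$
\mathbb E_\mu f\le\mathbb E_\gamma f+C\sqrt M\operatorname{Lip}(f).
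$$

**Proof:** By (2.2), $|||X|||^2=\sum_ac_a\zeta_a^2$ with $0\le c_a\le Cv^2$ and $\sum_a c_a\le CM$. Hence $\mathbb E_\gamma e^{2|||X|||^2}\le e^{CM}$ once $v$ is small.

Since $\|X\|_1\le|S|^{1/2}\|X\|_2$, Proposition 2.1 gives $\log(d\mu/d\gamma)\le CM+|||X|||^2$. Together with the entropy inequality,
$$
2\,\mathbb E_\mu|||X|||^2-CM\le\operatorname{Ent}(\mu|\gamma)\le CM+\mathbb E_\mu|||X|||^2 .
$$
So both $\mathbb E_\mu|||X|||^2$ and the entropy are $O(M)$. For the last claim, apply the entropy inequality to $t(f-\mathbb E_\gamma f)$ and optimize over $t>0$. $\square$

## 3 Removal of the Vertex Corrections

In this section $\mathcal H_0$ and the $A_a$ are arbitrary Hermitian matrices, $h>0$ is a number, and $\mathcal S(Y)=\sum_aA_aYA_a$. The first lemma is an elementary version of an estimate in [2].

**Lemma 3.1.** *Assume that $\|\sum_a\zeta_aA_a\|_2\le v|\zeta|$ for all $\zeta$. For standard Gaussian $\zeta$, let*
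$$
R=\Big(\mathcal H_0+\sum_a\zeta_aA_a-ih\Big)^{-1},\qquad\bar R=\mathbb ER,\qquad R_1=(\mathcal H_0-ih-\mathcal S(\bar R))^{-1}.
$$
*Then $\|\bar R-R_1\|_2\le h^{-4}v^2(\operatorname{tr}\mathcal S(1))^{1/2}$.*

**Proof:** Gaussian integration by parts gives $1=(\mathcal H_0-ih)\bar R-\mathbb E[\mathcal S(R)R]$. Hence
$$
\bar R-R_1=R_1\,\mathbb E[\mathcal S(R-\bar R)R].
$$
Both $R$ and $R_1$ have norm at most $h^{-1}$, the latter because $\operatorname{Im}\mathcal S(\bar R)\ge0$.

As an operator on the space of matrices, $\mathcal S$ has squared Hilbert–Schmidt norm
$$
\sum_{a,b}(\operatorname{tr}A_aA_b)^2\le v^2\operatorname{tr}\mathcal S(1),
$$
because the Gram matrix $(\operatorname{tr}A_aA_b)$ has norm at most $v^2$. The Poincaré inequality therefore gives
$$
\mathbb E\|\mathcal S(R-\bar R)\|_2^2\le\mathbb E\sum_a\|\mathcal S(RA_aR)\|_2^2\le h^{-4}v^2\cdot v^2\operatorname{tr}\mathcal S(1). \qquad\square
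$$

The second lemma is a quantitative form of the uniqueness theorem in [24].

**Lemma 3.2.** *For $i=1,2$ let $R_i=(\mathcal H_0-ih-\Sigma_i)^{-1}$, where $0\le\operatorname{Im}\Sigma_i\le b$ and $\|\Sigma_i-\mathcal S(R_i)\|\le\varepsilon\le h/2$. Then*
$$
\|R_1-R_2\|\le4(h+b)^2h^{-4}\varepsilon .
$$

**Proof:** Let $Y_i=h+\operatorname{Im}\Sigma_i$ and $\delta=\|Y_1^{-1/2}(\Sigma_1-\Sigma_2)Y_2^{-1/2}\|$. We have
$$
R_1-R_2=R_1(\Sigma_1-\Sigma_2)R_2,\qquad \operatorname{Im}R_1=R_1Y_1R_1^*,\qquad\operatorname{Im}R_2=R_2^*Y_2R_2 .
$$
By the Cauchy–Schwarz inequality,
$$
|\langle f,\mathcal S(R_1-R_2)f'\rangle|\le\delta\,\langle f,\mathcal S(\operatorname{Im}R_1)f\rangle^{1/2}\langle f',\mathcal S(\operatorname{Im}R_2)f'\rangle^{1/2}.
$$
Now $\mathcal S(\operatorname{Im}R_i)\le Y_i-h/2\le(1-c)Y_i$ with $c=h/(2h+2b)$. Hence $\delta\le(1-c)\delta+2\varepsilon/h$. The claim follows from $\|R_1-R_2\|\le h^{-2}(h+b)\delta$. $\square$

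## 4 Derivation of the Eliashberg Equations

In this section we prove Theorem 1.2.

**Step 1: Existence.** Let $\mathcal C$ be the set of sequences $w$ with the following properties:

- $\tilde\omega$ is odd and $\Phi$ is even under $\omega_n\mapsto-\omega_n$;
- $\tilde\omega_n/\omega_n\ge1$ and $\Phi_n\ge h$;
- $|w_n-(\omega_n,h)|\le\pi T\sum_l\Lambda(\nu_l)$.

For odd $x$ we have
$$
(\Lambda x)_n=\sum_{m\ge0}\big[\Lambda(\omega_n-\omega_m)-\Lambda(\omega_n+\omega_m)\big]x_m , \tag{4.1}
$$
and the bracket is nonnegative for $n\ge0$. Since $|g_m|\le\pi$, the right side of (1.4) maps $\mathcal C$ into itself. It is continuous for the product topology, in which the convex set $\mathcal C$ is compact. By the Schauder–Tychonoff theorem there is a solution in $\mathcal C$.

**Step 2: The Green's function.** Let $w$ be any solution with $\Phi>0$, and fix $N$. We apply Section 3 to $\Pi_N\mathcal X\Pi_N=\sum_a\zeta_aA_a$. By (2.2), the parameter $v^2$ of Lemma 3.1 is at most $C_Nv^2=o(1)$, and $\mathcal S(1)\le C$. Hence $\bar R=\mathbb E_\gamma R_N$ satisfies
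$$
\|\bar R-R_1\|_2=o(\sqrt M). \tag{4.2}
$$

The law $\gamma$ is invariant under translations in space and time, so $\bar R$ and $R_1$ are block diagonal. On block diagonal matrices,
$$
\mathcal S(Y)(n,p)=\frac TM\sum_m\sum_{p'\in S}\lambda_{p-p'}\,d_{p-p'}(\omega_n-\omega_m)\,\sigma_2Y(m,p')\sigma_2 . \tag{4.3}
$$
Thus $\|\mathcal S(Y)\|\le CM^{-1/2}\|Y\|_2$, and (4.2) gives $\|\mathcal S(\bar R)-\mathcal S(R_1)\|=o(1)$.

Next define
$$
R_*(n,p)=(\tilde\omega_n\sigma_1+\xi_p\sigma_2-i\Phi_n)^{-1}=\frac{\tilde\omega_n\sigma_1+\xi_p\sigma_2+i\Phi_n}{|w_n|^2+\xi_p^2}.
$$
Its self-energy is $\Sigma_*=-(\tilde\omega_n-\omega_n)\sigma_1+i(\Phi_n-h)$. We use (4.3), Lemma A.1(c), equation (1.4), and the bound $|g_m|\le C/N$ for the omitted frequencies. This gives
$$
\|\Sigma_*-\mathcal S(R_*)\|\le C/N+o(1).
$$
For large $N$, Lemma 3.2 yields $\|R_1-R_*\|\le C/N+o(1)$, with $C$ independent of $N$.

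It remains to pass from $\gamma$ to $\mu$. Let $f$ be the Hilbert–Schmidt norm of the block diagonal part of $R_N-\bar R$. Both $f$ and each entry of $R_N$ have Lipschitz constant at most $C_Nv$. The Poincaré inequality, applied to the $O(NM)$ entries involved, gives $\mathbb E_\gamma f\le C_Nv\sqrt M$. By Proposition 2.3, also $\mathbb E_\mu f=o(\sqrt M)$.

Combining these bounds with Propositions 2.2 and 2.3, we obtain
$$
\frac1M\sum_{p\in S}\|\mathbb E_\mu R(n,p)-R_*(n,p)\|\le CN^{-1/4}+o(1).
$$
Now let $N\to\infty$. Since $R_*(n,p)\,i\sigma_1=(\xi_p\sigma_3-\Phi_n\sigma_1-i\tilde\omega_n)^{-1}$, Proposition 2.1 gives the asserted convergence. The limit determines $w$, which proves uniqueness.

**Step 3: Thermodynamics.** The spectral representation reads
$$
\mathcal G_n(p)=\int\frac{\mathsf m_p(dE)}{E-i\omega_n},
$$
where $\mathsf m_p$ is a positive matrix-valued measure of total mass $1$. Since $[\Psi,H_{\rm ep}]=B\Psi$ and $X$ has zero diagonal,
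$$
\int E\,\mathsf m_p(dE)=B_0(p),\qquad \sum_p\operatorname{tr}\int E^2\,\mathsf m_p(dE)=\langle\operatorname{tr}B^2\rangle\le CM .
$$
The last bound follows from Proposition 2.3.

Equal-time expectations are obtained by integrating the Fermi function $\frac12-T\sum_n(E-i\omega_n)^{-1}$ against $\mathsf m_p$. In this way we find
$$
\langle P\rangle=-T\sum_n\sum_p\mathcal G_n(p)_{12},\qquad
\langle d\Gamma(X)\rangle=T\sum_n\sum_p\operatorname{tr}\big[(B_0(p)-i\omega_n)\mathcal G_n(p)-1\big].
$$
These terms are the Stieltjes transforms of $(\mathsf m_p)_{12}$ and of $\operatorname{tr}(B_0-E)\mathsf m_p$, which both have total mass zero. By the moment bound, both sums over $p$ are therefore $O(M\omega_n^{-2})$. Step 2 and dominated convergence give
$$
\operatorname{Lim}\frac{\langle P\rangle}M=T\sum_ny_n,\qquad
\operatorname{Lim}\frac{\langle d\Gamma(X)\rangle}M=-2T\sum_n\big(w_n-(\omega_n,h)\big)\cdot g_n=-2T^2\langle g,\Lambda g\rangle .
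$$

Finally, replace $\lambda$ by $t\lambda$. Then $\partial_tF=\langle d\Gamma(X)\rangle/2t$, and this is $O(Mt^{-1/2})$ uniformly in $t\in(0,1]$. Integration over $t$ proves (1.6). $\square$

## 5 Analysis of the Eliashberg Equations

In this section we prove Theorem 1.3. All constants are independent of $K$ and $h$. We call $w$ a *limiting solution* if $\tilde\omega_n/\omega_n\ge1$, $\Phi_n\ge0$, and
$$
w_n=(\omega_n,0)+\pi T(\Lambda e)_n,\qquad e_n=w_n/|w_n| .
$$
We call it *stable* if $\pi T\Lambda\le\operatorname{diag}(|w_n|)$ as quadratic forms.

**Lemma 5.1.** *If $w$ is a stable limiting solution, then $e$ maximizes $\mathcal E$. If $\mathfrak k(\beta)<1$, the only maximizer is $e^{\rm nor}$. If $\mathfrak k(\beta)>1$, then $\sup\mathcal E>0$.*

**Proof:** For a limiting solution, $\Phi$ is bounded. So $e_n^{(2)}=O(|n|^{-1})$, hence $\Phi_n=O(|n|^{-1})$ by the equation, and finally $|e_n-e_n^{\rm nor}|=O(n^{-2})$. Thus $\mathcal E(e)$ is defined.

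Let $e'$ be any other configuration and $\delta=e'-e$. Then $e_n\cdot\delta_n=-|\delta_n|^2/2$, and
$$
\mathcal E(e')-\mathcal E(e)=2\pi T\sum_nw_n\cdot\delta_n+\pi^2T^2\langle\delta,\Lambda\delta\rangle
=-\pi T\Big[\sum_n|w_n||\delta_n|^2-\pi T\langle\delta,\Lambda\delta\rangle\Big].
$$
This proves the first claim. The other two follow from the same identity applied to $e=e^{\rm nor}$, for which $|w_n|=z_n$. For $\mathfrak k>1$ we choose $\delta$ small and finitely supported. $\square$

Let $\varrho(r)=2\arctan(K/r)$, so that $|\varrho'(r)|\le\min(2/K,\,1/r,\,2K/r^2)$. For large $K$, the equation for the normal solution is a contraction in the supremum norm, and it preserves oddness. By (4.1) it has a unique solution. We denote the corresponding $g$ by $g^{\rm nor}=(x^{\rm nor},0)$.

For a solution of (1.4), put $a_n=\varrho(|w_n|)/|w_n|$. If $h>0$, then $\Phi\ge T\Lambda(a\Phi)$ with $\Phi>0$. The Schur test gives
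$$
T\Lambda\le\operatorname{diag}(a_n^{-1}). \tag{5.1}
$$
This inequality is inherited by pointwise limits as $h\downarrow0$.

**Lemma 5.2.** *Consider a sequence of solutions of (1.4) in $\mathcal C$ that satisfy (5.1), with $K\to\infty$ and $0\le h\le K^{-2}$. Along a subsequence, $w$ converges pointwise to a stable limiting solution, and*
$$
T^2\langle g,\Lambda g\rangle-T^2\langle g^{\rm nor},\Lambda g^{\rm nor}\rangle\to\mathcal I(e).
$$
*The left side is bounded uniformly for kernels $t\Lambda$, $0\le t\le1$, in the equation.*

**Proof:** The first claim follows from compactness and (5.1). We have $|y_n|\le C/|\omega_n|$, so $y\to\pi e^{(2)}$ in $\ell^2$.

Let $x'_n=\operatorname{sgn}(\omega_n)\varrho(|\tilde\omega_n|)$. Then $|x_n-x_n'|\le C\Phi_n^2/\omega_n^2$, so $x-x'\to\pi(e^{(1)}-\operatorname{sgn}\omega)$ in $\ell^1$. The sequence $x'-x^{\rm nor}$ is summable because $|\varrho'|\le2K/r^2$. Moreover,
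$$
\|x'-x^{\rm nor}\|_{\ell^1}\le\frac2K\|\tilde\omega-\tilde\omega^{\rm nor}\|_{\ell^1}\le\frac CK\|x-x^{\rm nor}\|_{\ell^1}.
$$
Hence $x'-x^{\rm nor}\to0$ in $\ell^1$. We conclude by writing the difference in the statement as
$$
T^2\langle y,\Lambda y\rangle+T^2\langle x-x^{\rm nor},\Lambda(x+x^{\rm nor})\rangle . \qquad\square
$$

**Proof of Theorem 1.3:** Take $h=K^{-2}$, so that $|\mathcal P_K(h)-\mathcal P_K(0)|\le4/K$. Let $\mathcal E_t^*$ be the maximum of $\mathcal E$ for the kernel $t\Lambda$. This is a convex function of $t$, and it vanishes for small $t$. For every maximizer $e$ at the value $t$, the number $\mathcal I(e)$, defined with the kernel $\Lambda$, is a subgradient.

By Lemmas 5.1 and 5.2, the integrand in $\mathcal P_K(h)-\mathcal P_K^{\rm nor}$ is bounded and converges to $\partial_t\mathcal E^*_t$ for almost every $t$. This proves the formula for the free energy.

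(a) Along any sequence $K\to\infty$, choose $h\le K^{-2}$ so small that $T\sum_ny_n\le m_K+1/K$. A subsequence converges to a maximizer $e\ne e^{\rm nor}$. Since $\tilde\omega_n$ has the sign of $\omega_n$, some $e_n^{(2)}$ is positive. Hence $\liminf m_K>0$.

(b) Suppose that $m_K>0$ along a sequence $K\to\infty$. For each such $K$, let $h\downarrow0$ along a subsequence. We obtain a solution with $h=0$ and $\Phi\neq0$ that satisfies (5.1). Then $a^{1/2}\Phi\in\ell^2$ is an eigenvector of $Ta^{1/2}\Lambda a^{1/2}$ with eigenvalue $1$.

By Lemmas 5.1 and 5.2, $a_n\to\pi/z_n$. The convergence is uniform in $n$ because $a_n\le\pi/|\omega_n|$. So the norm of this operator tends to $\mathfrak k(\beta)<1$, which is a contradiction.

Finally, (4.1) gives $\pi T(1+\bar\lambda)\le z_n\le(1+\bar\lambda)|\omega_n|$. The first bound implies
$$
\mathfrak k\le\frac{\sum_l\Lambda(\nu_l)}{1+\bar\lambda}\to\frac{\bar\lambda}{1+\bar\lambda}\qquad\text{as }T\to\infty .
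$$
The second bound, with the test sequence $|\omega_n|^{-1}1_{|\omega_n|\le1}$ for the quotient $\pi T\langle f,\Lambda f\rangle/\langle f,zf\rangle$, implies $\mathfrak k\ge c\log\beta$ as $T\to0$. $\square$

## 6 The BCS Limit

In this section we prove Theorem 1.1. Let
$$
J(\Phi)=\tfrac12I'(\Phi)=\int_{-K}^K\frac{\Phi\tanh(\beta E/2)}{2E}\,d\xi,\qquad E=\sqrt{\xi^2+\Phi^2}.
$$
The function $J(\Phi)/\Phi$ is strictly decreasing. So for $h>0$ the equation $\Phi=h+t\bar\lambda J(\Phi)$ has a unique positive solution $\Phi_t$, and the maximum in (1.5) is attained only at $\Delta=\Phi_1-h$. Differentiating the maximum with respect to the coupling gives
$$
\max_\Delta\big\{I(h+\Delta)-\Delta^2/\bar\lambda\big\}=I(h)+\int_0^1\bar\lambda J(\Phi_t)^2\,dt . \tag{6.1}
$$
Both sides of (1.5) are Lipschitz in $h$, so it suffices to treat $h>0$.

**Step 1: Upper bound on $F(H_{\rm F})$.** We use the Gibbs state of $H_0(\Phi_1)$ as a trial state. Let $\gamma_p$ be its occupation numbers and $\alpha_p=\langle c_{-p,\downarrow}c_{p,\uparrow}\rangle$. By Wick's theorem, for $k\neq0$,
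$$
\langle\rho_k^*\rho_k\rangle=2\sum_p\big[\gamma_p(1-\gamma_{p+k})+\alpha_p\alpha_{p+k}\big]\le CM(1+|k|).
$$
So the repulsion contributes $O(M/k_F^2)$.

The same formula, restricted to $S$, holds for $\rho_k^S$. We have $\int_{-K}^K\gamma\,d\xi=K$ and $\int_{-K}^K\alpha\,d\xi=J(\Phi_1)$. By Lemma A.1(c), the attraction contributes $-M\bar\lambda(K^2+J(\Phi_1)^2)+o(M)$. With $\Delta=\bar\lambda J(\Phi_1)$, this proves the inequality "$\ge$" in (1.5).

**Step 2: Comparison with fast phonons.** For the converse we may drop $V$, since $\hat V\ge0$. Then $H_{\rm F}=H_0(h)-\frac12\sum_jd\Gamma(X_j)^2$. Let $\beta<\infty$, let $\Omega\ge1$ be constant, and let $H_{\rm ph}$ be the free phonon Hamiltonian. Completing the square in (2.1) gives
$$
H_{\rm ep}=H_{\rm F}+\tfrac12\sum_j\big[\Omega^2\varpi_j^2+(q_j+d\Gamma(X_j))^2-\Omega\big].
$$

**Lemma 6.1.** *With $C$ independent of $\Omega$, we have $F(H_{\rm ep})\le F(H_{\rm F})+F(H_{\rm ph})+CM\Omega^{-1/2}$.*

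**Proof:** Let $Y=\sum_j\varpi_jX_j$ and $\mathcal U=e^{i\,d\Gamma(Y)}$. Our trial state is the product of the Gibbs states of $H_{\rm F}$ and $H_{\rm ph}$, conjugated by $\mathcal U$. In the product state, $\langle\varpi_j^2\rangle\le C/\Omega$. Hence $\langle\|Y\|_2^2\rangle\le CM/\Omega$ and $\langle\|Y\|_1\rangle\le CM\Omega^{-1/2}$.

Let $X_j(t)=e^{-itY}X_je^{itY}$. Then
$$
\mathcal U^*(q_j+d\Gamma(X_j))\,\mathcal U=q_j+d\Gamma\Big(X_j(1)-\int_0^1X_j(t)\,dt\Big).
$$
The second term depends on the phonons only through $\varpi$. Its anticommutator with $q_j$ has expectation zero, because the phonon Gibbs state has a real kernel in the $\varpi$-representation.

To estimate the squares, write
$$
X_j=\int f_j(x)\,|\psi_x\rangle\langle\psi_x|\,dx,\qquad \psi_x(p)=L^{-3/2}e^{-ip\cdot x}\quad(p\in S).
$$
The $f_j$ are mutually orthogonal multiples of sines and cosines, with $\|f_j\|^2_{L^2}\le CL^3/M$. For any linear map $\Theta$ on matrices and any unit vector $\phi$, Bessel's inequality gives
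$$
\sum_j\|d\Gamma(\Theta X_j)\phi\|^2\le\frac{CL^3}M\int\big\|\Theta(|\psi_x\rangle\langle\psi_x|)\big\|_1^2\,dx .
$$
We have $\|\psi_x\|^2=|S|/L^3$ and $\int\|Y\psi_x\|^2dx=\|Y\|_2^2$. It follows that
$$
\sum_jd\Gamma(X_j)^2\le CM,\qquad\sum_jd\Gamma(X_j(t)-X_j)^2\le C\|Y\|_2^2\quad(0\le t\le1).
$$
So the conjugation changes the phonon energy by $O(M/\Omega)$ and the attraction by $O(M\Omega^{-1/2})$. It changes the quadratic operator $H_0(h)$ by at most $C\|Y\|_1$ in norm. The entropy is unchanged. $\square$

**Step 3: The limit $\Omega\to\infty$.** By Lemma 6.1, (1.6) and (6.1), it remains to show that $T^2\langle g^t,\Lambda g^t\rangle$ is bounded uniformly in $t$ and $\Omega$, and that
$$
\limsup_{\Omega\to\infty}T^2\langle g^t,\Lambda g^t\rangle\le\bar\lambda K^2+\bar\lambda J(\Phi_t)^2 . \tag{6.2}
$$

Here $\Lambda=\bar\lambda d$ with $d(\nu_l)=\int_0^\beta D(s)e^{i\nu_ls}ds$. The function $D$ is a probability density which concentrates at the endpoints of $[0,\beta]$ as $\Omega\to\infty$. We have $T\sum_m\sin(\omega_ms)/\omega_m=\frac12$ on $(0,\beta)$. Therefore
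$$
b_n:=T\sum_m\frac{d(\omega_n-\omega_m)}{\omega_m}=\frac12\int_0^\beta D(s)\sin(\omega_ns)\,ds\to0,\qquad T\sum_n\frac{b_n}{\omega_n}=\frac14 .
$$
For $m\ge0$ we have $0\le x_m\le2K/\omega_m$. By (4.1),
$$
|\tilde\omega_n-\omega_n|\le2K\bar\lambda|b_n|\to0,\qquad T^2\langle x,\Lambda x\rangle\le\bar\lambda K^2 .
$$

Next, (1.6) and $\|P+P^*\|\le|S|$ imply $T\sum_ny_n\le K$. Hence $\Phi_n\le h+\bar\lambda K$ and $y_n\le C/\omega_n^2$. Along any subsequence on which $y$ converges, $\Phi_n$ therefore tends to a constant $\Phi=h+t\bar\lambda T\sum_my_m$. In the limit $T\sum_my_m=J(\Phi)$, so $\Phi=\Phi_t$. Thus $T^2\langle y,\Lambda y\rangle\to\bar\lambda J(\Phi_t)^2$, and this quantity never exceeds $\bar\lambda K^2$. This proves (6.2), and hence (1.5) for $\beta<\infty$.

**Step 4: Conclusion.** The entropy of the electrons in $S$ is at most $CM$. So for $V=0$, the left side of (1.5) changes by at most $CT$ when we pass to $\beta=\infty$. Letting $T\to0$ gives "$\le$" for $\beta=\infty$, and Step 1 applies to this case directly.

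Finally, $F(H_{\rm F})$ is concave in $h$, and the right side of (1.5) is differentiable for $h>0$. Hence $\operatorname{Lim}M^{-1}\operatorname{Re}\langle P\rangle=J(\Phi_1)$. As $h\downarrow0$, this tends to $\Delta_\beta/\bar\lambda$. $\square$

## 7 The Full Band and the Random Phase Approximation

In this section we prove Theorem 1.4. We write $A\prec A'$ if $A\le C_\epsilon k_F^\epsilon A'$ for every $\epsilon>0$ and all large $L$. The constant $C_0$ is universal.

Let $W=1+|\xi|$, so that $h=\eta W$ and $\|W^{1/2}RW^{1/2}\|\le\eta^{-1}\prec1$. The operator $|R_0|$ is scalar on each block and is at most $\sqrt2(|\omega_n|+|\xi_p|)^{-1}$. Its integral over $\xi$ is at most $C_0\ell_n$, where
$$
\ell_n=\log(1+k_F/|\omega_n|),\qquad T\sum_n\ell_n^2\le C_0k_F .
$$
Since $\lambda_k\le\lambda_0|k|/k_F$, Lemma A.1(a) gives
$$
\frac{\lambda_kT}M\sum_{n,p}|R_0(n,p)|\,|R_0(n+l,p+k)|\le C_0\lambda_0,\qquad
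\frac{\lambda_k}M\|W^{-1/2}\tau_kW^{-1/2}\|_2^2\prec k_F^{-1}. \tag{7.1}
$$

We will use two published results.

- For a centered Hermitian Gaussian matrix $Y$, we have $\mathbb E\operatorname{tr}Y^{2m}\le(2m-1)!!\operatorname{tr}(\mathbb EY^2)^m$ [15].
- If $\gamma'$ is a product of Gaussians with variances at most $2$, then $\mu$ and $\gamma'$ admit a coupling with $\mathbb E|\zeta^\mu-\zeta|^2\le4\operatorname{Ent}(\mu|\gamma')$ [31].

### 7.1 The Screened Phonon Measure

Define the polarization
$$
\chi_{k,l}=-\frac TM\operatorname{Re}\sum_{n,p}\operatorname{tr}\big[R_0(n,p)\,\sigma_2\,R_0(n+l,p+k)\,\sigma_2\big].
$$
It is even in $k$ and in $l$. For the coordinate $\zeta_a$ belonging to $(k,l)$, put $\kappa_a=\lambda_kd_k(\nu_l)\chi_{k,l}$. Then
$$
-\operatorname{Re}\operatorname{tr}(R_0\mathcal X)^2=\sum_a\kappa_a\zeta_a^2 .
$$
As $L\to\infty$, the numbers $\chi_{k,0}$ converge uniformly to a continuous radial function $\chi'_k$. By dominated convergence, $\chi_k'\to\chi(r)$ as $k_F\to\infty$ with $|k|=rk_F$.

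Put $\kappa'_a=\lambda_kd_k(\nu_l)\chi_k'$. By (7.1), $|\kappa_a|$ and $|\kappa_a'|$ are at most $C_0\lambda_0\le\frac12$. Let $\gamma'$ be the Gaussian measure in which $\zeta_a$ has variance $(1-\kappa'_a)^{-1}$. This amounts to replacing $d_k$ by the RPA propagator
$$
d_k'(\nu)=\frac{\Omega_k^2}{(1-\lambda_k\chi_k')\Omega_k^2+\nu^2}.
$$

**Proposition 7.1.** *If $\lambda_0$ is small enough, then $\operatorname{Ent}(\mu|\gamma')\prec Mk_F^{2/3}$.*

**Proof:** Interpolating between the resolvent identity and the trivial bound gives
$$
\|R_0(n+l,p)-R_0(n,p)\|\le C|\nu_l|^{1/2}\big(|R_0(n,p)|^{3/2}+|R_0(n+l,p)|^{3/2}\big).
$$
Lemma A.1(a) and the rearrangement inequality then yield
$$
\lambda_k|\chi_{k,l}-\chi_{k,0}|\le\frac{C|\nu_l|^{1/2}}{k_F}\,T\sum_n\frac{\ell_n}{|\omega_n|^{1/2}}\le C\Big(\frac{|\nu_l|}{k_F}\Big)^{1/2}.
$$
There are $O(Mk_F)$ momenta $k$, so $\sum_a|\kappa_a-\kappa_a'|\le CMk_F^{1/2}$.

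Let $Z=|R_0|^{1/2}\mathcal X|R_0|^{1/2}$. By (7.1), $\|Z\|_2^2\le C_0\lambda_0\sum_ad_k(\nu_l)\zeta_a^2$. With $\mathcal S$ as in (4.3), now for $\gamma'$, we have
$$
\mathcal S(|R_0|)(n,p)\le C\sum_m(1+|n-m|)^{-2}\ell_m\prec1,\qquad\mathcal S(W^{-1})\prec1,\qquad\operatorname{tr}|R_0|^2\prec M .
$$
We apply the moment inequality with $m=2$, using the Hermitian dilation for the last bound below. This gives
$$
\mathbb E_{\gamma'}\|Z\|_2^2\le CMk_F,\qquad\mathbb E_{\gamma'}\|Z\|_4^4\prec M,\qquad\mathbb E_{\gamma'}\big\|W^{-1/2}\mathcal X|R_0|^{1/2}\big\|_4^4\prec Mk_F . \tag{7.2}
$$

Let $f=\log(\mathcal D/\mathcal D|_{X=0})$, and let $R_t$ be the resolvent with $\mathcal X$ replaced by $t\mathcal X$. Differentiating in $t$, and using that $X$ has zero diagonal, we find
$$
f=\int_0^1\operatorname{tr}[(R_t-R_0)\mathcal X]\,dt=\log{\det}_2(1+UZ),\qquad U=R_0|R_0|^{-1}.
$$
Here $U$ is unitary and $\det_2$ is the regularized determinant [30]. With $G=f-\frac12\sum_a\kappa'_a\zeta_a^2$ we have $d\mu/d\gamma'=e^G/\mathbb E_{\gamma'}e^G$. The entropy is finite by Proposition 2.1, and Jensen's inequality gives
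$$
\operatorname{Ent}(\mu|\gamma')\le\mathbb E_\mu G-\mathbb E_{\gamma'}G .
$$

*Lower bound on $\mathbb E_{\gamma'}G$.* We expand $R_t$ to third order. The term of $f$ that is cubic in $\mathcal X$ has mean zero. The remainder is bounded by
$$
\big|\operatorname{tr}(R_t\mathcal XR_0\mathcal XR_0\mathcal XR_0\mathcal X)\big|\le\eta^{-1}\big\|W^{-1/2}\mathcal X|R_0|^{1/2}\big\|_4^2\,\|Z\|_4^2 .
$$
By (7.2), $-\mathbb E_{\gamma'}G\prec Mk_F^{1/2}$.

*Upper bound on $\mathbb E_\mu G$.* For $z\in\mathbb C$ and $0<\delta\le1$,
$$
\operatorname{Re}\big[\log(1+z)-z+z^2/2\big]\le C_0\min(|z|^2,|z|^3)\le C_0\delta|z|^2+C_0(|z|-\delta)_+^2 .
$$
We sum over the eigenvalues of $UZ$ and use Weyl's inequality [30]. This gives
$$
G\le\tfrac12\sum_a|\kappa_a-\kappa_a'|\zeta_a^2+C_0\delta\|Z\|_2^2+C_0\operatorname{tr}(|Z|-\delta)_+^2=:Q .
$$
The last trace is the squared Hilbert–Schmidt distance from $Z$ to the operator norm ball of radius $\delta$. Hence $\sqrt Q$ is Lipschitz in $\zeta$, with constant at most $(C_0\lambda_0)^{1/2}$. The coupling gives
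$$
\mathbb E_\mu Q\le2\,\mathbb E_{\gamma'}Q+C_0\lambda_0\operatorname{Ent}(\mu|\gamma').
$$
Choose $\delta=k_F^{-1/3}$ and use $(|z|-\delta)_+^2\le\delta^{-2}|z|^4$. Then (7.2) gives $\mathbb E_{\gamma'}Q\prec Mk_F^{2/3}$. For small $\lambda_0$, the entropy term can be absorbed into the left side. $\square$

### 7.2 Comparison of the Resolvents

By the coupling, $\mathbb E_\mu|||X|||^2\le CMk_F^2$. By Proposition 2.2 we may therefore replace $R$ by $R_N$ with $N=k_F^{20}$, at a cost $o(M)$ in trace norm. All operators now act on the range of $\Pi_N$, whose dimension is $O(Mk_F^{21})$. Put
$$
\mathcal Y=W^{-1/2}\mathcal XW^{-1/2},\qquad\tilde R=W^{1/2}R_NW^{1/2}=(W^{-1}\mathcal H_0+\mathcal Y-i\eta)^{-1}.
$$
Fix $n$. Let $O$ be the projection onto the frequency $\omega_n$ and the momenta with $|\xi_p|\le\log^3k_F$, so that $\operatorname{rank}O\prec M$. We need to compute $\mathbb E_\mu\operatorname{tr}(A\tilde R)$ up to $o(M)$, for contractions $A=OAO$.

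Let $\mathcal Y^t$ be the translate of $\mathcal Y$ by the time $t$. Under $\gamma'$ we have $\|\mathbb E\mathcal Y^2\|\prec1$ and $\|\mathbb E(\mathcal Y^t-\mathcal Y)^2\|\prec|t|$. We use Hölder's inequality for Schatten norms, and the moment inequality with large $m$. For any random contraction $A'$, they give
$$
\mathbb E\|\mathcal YA'O\|_2^2\prec M,\qquad\mathbb E\|(\mathcal Y^t-\mathcal Y)A'O\|_2^2\prec|t|M . \tag{7.3}
$$

Conjugation by $e^{it\omega}$ turns $\tilde R$ into the resolvent for a time translate of $\mathcal Y$. So the resolvent identity and (7.3) imply
$$
\mathbb E\|(e^{it\omega}-e^{it\omega_n})\tilde RO\|_2^2\prec|t|M .
$$
Averaging over $0\le t\le1/N'$ gives, for $N'\ge2|n|+2$,
$$
\mathbb E_{\gamma'}\|\Pi_{N'}^\perp\tilde RO\|_2^2\prec M/N' . \tag{7.4}
$$

*Passage from $\mu$ to $\gamma'$.* Under the coupling, let $\mathcal Y+\mathcal Y'$ and $\tilde R^\mu$ be the operators belonging to $\zeta^\mu$. By (7.1) and Proposition 7.1,
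$$
\mathbb E\|\mathcal Y'\Pi_{N'}\|_2^2\prec N'Mk_F^{-1/3}.
$$
We insert a dyadic decomposition in frequency between $\mathcal Y'$ and $\tilde R$, and use (7.4). Each of the $O(\log k_F)$ pieces contributes $\prec(N'Mk_F^{-1/3})^{1/2}(M/N')^{1/2}$. Hence
$$
\mathbb E\big|\operatorname{tr}A(\tilde R^\mu-\tilde R)\big|=\mathbb E\big|\operatorname{tr}(A\tilde R^\mu\mathcal Y'\tilde RO)\big|\prec Mk_F^{-1/6}.
$$

*Reduction of the frequency range.* Let $N_1=k_F^{1/2}$, and let $\tilde R_1$ be the resolvent compressed to the range of $\Pi_{N_1}$. By (7.3) and (7.4),
$$
\mathbb E_{\gamma'}\big|\operatorname{tr}A(\tilde R-\tilde R_1)\big|\le\mathbb E_{\gamma'}\|\mathcal Y\tilde R_1^*O\|_2\,\|\Pi_{N_1}^\perp\tilde RO\|_2\prec Mk_F^{-1/4}.
$$

*The self-consistent equation.* We apply Lemma 3.1 to $\Pi_{N_1}\mathcal Y\Pi_{N_1}$, with $h=\eta$. By (7.1), $v^2\prec N_1/k_F$ and $\operatorname{tr}\mathcal S(1)\prec N_1M$. So the error in Lemma 3.1 is $\prec k_F^{-1/4}\sqrt M$.

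Since $\sum_pW_p^{-2}\le CM$, we again have $\|\mathcal S(Y)\|\le CM^{-1/2}\|Y\|_2$ for block diagonal $Y$. We can therefore apply Lemma 3.2 as in Section 4, with $b\prec1$ and $\varepsilon\prec k_F^{-1/4}$. It shows that, up to an error $o(M)$, we may replace $R_N$ by any solution of the self-consistent equation with frequencies $|n+\frac12|<N_1$ and with a self-energy $\prec1$. Since $L\to\infty$ first, the sums over $p$ in this equation may be replaced by integrals.

### 7.3 Conclusion of the Proof of Theorem 1.4

Write $u=|p|/k_F$, so that $\xi=k_F(u^2-1)$. We look for a solution of the form
$$
R_*(n,p)=\big(\tilde\omega_n(u)\sigma_1+(\xi+s_n(u))\sigma_2-i(h+\varphi_n(u))\big)^{-1}.
$$
With $D_n=\tilde\omega_n^2+(\xi+s_n)^2+(h+\varphi_n)^2$, the equation reads
$$
(\tilde\omega_n-\omega_n,\,-s_n,\,\varphi_n)(u)=T\sum_m\int_{-k_F}^{k_F}u'\Lambda_{n-m}(u,u')\,\frac{(\tilde\omega_m,\,\xi'+s_m,\,h+\varphi_m)}{D_m}(u')\,d\xi', \tag{7.5}
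$$
where
$$
\Lambda_l(u,u')=\frac1{2uu'}\int_{|u-u'|}^{u+u'}\lambda(r)\,d'_{rk_F}(\nu_l)\,r\,dr .
$$

Since $D_m\ge h^2$, the right side of (7.5) is $\prec1$. As in Section 4, Schauder's theorem gives a continuous solution with $\tilde\omega$ odd in the frequency, $s$ and $\varphi$ even, $\tilde\omega_n/\omega_n\ge1$ and $\varphi\ge0$.

For $u\ge\frac12$, the function $u'\Lambda_l(u,u')$ is Lipschitz in $(u,u')$ with constant $C(1+l^2)^{-1}$. Hence, for $|\xi|\le k_F^{1/2}$, the unknowns differ by $\prec k_F^{-1/2}$ from their values at $u=1$. We denote these values by $w_n=(\tilde\omega_n,\varphi_n)$ and $s_n$. We obtain
$$
D_m\ge c\big(|w_m|^2+(\xi+s_m)^2\big)\quad\text{if }|\xi|\le k_F^{1/2},\qquad
D_m\ge c(\omega_m^2+\xi^2)\quad\text{otherwise.}
$$
Inserted into (7.5), these bounds have three consequences.

- We have $|s_n|\le C\log k_F$.
- The term $h$ in the numerator contributes $O(\eta\log k_F)=o(1)$.
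- We have $|w_n-(\omega_n,0)|\le C$.

Pass to a subsequence on which $w$ converges pointwise. We shift $\xi'$ by $s_m$, and note that $\eta|s_m|\to0$ and $\Lambda_l(1,1)\to\Lambda_{\rm RPA}(\nu_l)$. By dominated convergence, the limit is a limiting solution for the kernel $\Lambda_{\rm RPA}$. In the same way,
$$
\int_{|\xi|\le\log^3k_F}\frac{u\,d\xi}{D_n}\to\frac\pi{|w_n|},\qquad
\int_{|\xi|\le\log^3k_F}\frac{(\tilde\omega_n,\,h+\varphi_n)}{D_n}\,u\,d\xi\to\pi e_n . \tag{7.6}
$$

The function $h+\varphi$ is a positive supersolution of the third equation in (7.5). By the Schur test, the kernel $TD_n^{-1/2}\Lambda_{n-m}D_m^{-1/2}$ has norm at most $1$ with respect to the measure $u\,d\xi$. We test it on $f_nD_n^{-1/2}1_{|\xi|\le\log^3k_F}$ with finitely supported $f$. By (7.6), we obtain $\pi T\Lambda_{\rm RPA}\le\operatorname{diag}(|w_n|)$ in the limit.

So $w$ is stable, and $e$ maximizes $\mathcal E$ by Lemma 5.1. By Proposition 2.1, Section 7.2 and (7.6), the quantities in Theorem 1.4 converge to $e_n$. The last assertion of the theorem follows from Lemma 5.1, because $\tilde\omega_n$ has the sign of $\omega_n$. $\square$

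## A Appendix: Lattice Estimates and Riemann Sums

**Lemma A.1.** *(a) Let $f$ and $f'$ be functions of the form $(a+|\xi|)^{-s}$, with $a\ge\min(1,\pi T)$ and $0\le s\le2$. For large $L$ and all $k\neq0$,*
$$
\sum_{p,\,p+k\in S}f(\xi_p)f'(\xi_{p+k})\le\frac{C_0M}{|k|}\int_{-K}^Kf\,d\xi\int_{-K}^Kf'\,d\xi .
$$

*(b) For fixed $K$, the bounds (2.2) hold.*

*(c) Let $K$ be fixed, let $f$ be continuous, and let $\phi$ be bounded and continuous on $(0,3]$. Then, uniformly in $p\in S$,*
$$
\operatorname{Lim}\frac1M\sum_{p'\in S,\ |p-p'|>k_c}\phi\Big(\frac{|p-p'|}{k_F}\Big)f(\xi_{p'})=\frac12\int_0^2\phi(r)\,r\,dr\int_{-K}^Kf\,d\xi .
$$

**Proof:** (a) For large $L$, the summand varies by a bounded factor over each lattice cell. So the sum is bounded by $C_0L^3$ times the corresponding integral, with $K$ replaced by $2K$. In the bipolar coordinates $r=|p|$ and $r'=|p+k|$, the volume element is $2\pi|k|^{-1}rr'\,dr\,dr'$. Since $r\,dr=k_F\,d\xi/2$, the claim follows.

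(b) We have $\sum_jX_j^2=M^{-1}\sum_k\lambda_k\tau_k^*\tau_k\le C|S|/M\le C$. Taking the trace gives the second bound. By (a) and the bound $\|\tau_k\|_2^2\le|S|$,
$$
\|X_j\|_2^2=\frac{\lambda_k\|\tau_k\|_2^2}M\le\frac{C\lambda_k}{1+|k|}.
$$
By (1.1), the right side tends to zero uniformly in $k$.

(c) As $L\to\infty$, the normalized sum converges to an integral with respect to $(|p'|/k_F)\,d\xi'$ and the normalized measure on directions. On $S$ we have $|p'|/k_F\to1$. The distance $r$ from a point of the unit sphere to a uniformly distributed one has law $r\,dr/2$ on $[0,2]$. The excluded directions have measure $O((k_c/k_F)^2)$, which tends to zero. $\square$
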